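# Nonperturbative Anderson localization at every Diophantine frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization for one-frequency quasiperiodic Schrödinger operators at every Diophantine frequency and every phase outside a set of Hausdorff dimension zero. For trigonometric polynomial potentials this holds throughout the regime of positive Lyapunov exponent. For arbitrary nonconstant analytic potentials it holds above a coupling threshold that is independent of the frequency. The proof transports a hypothetical interval of resonant energies into the complex plane, where a zero count rules it out.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $v:\mathbb T\to\mathbb R$ be analytic and nonconstant, and consider
$$(H_\theta\psi)(n)=\psi(n+1)+\psi(n-1)+v(\theta+n\alpha)\psi(n)$$
on $\ell^2(\mathbb Z)$. Throughout, $\alpha$ is Diophantine: $\|k\alpha\|_{\mathbb T}\ge c_0|k|^{-\tau}$ for all $k\ne0$ and some $c_0,\tau>0$. Let $L(E)$ be the Lyapunov exponent.

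Bourgain and Goldstein [BG] proved that $L>0$ implies localization for a fixed phase and almost every frequency. Their argument, like its refinement [GS], removes an implicit set of frequencies that depends on the potential. Whether localization holds at *every* Diophantine frequency, for almost every phase, is a long-standing problem; see [J2] and [CSZ, §1].

The best previous results at a fixed frequency are of two kinds.

* **Nonperturbative results for special classes.** Jitomirskaya [J1] treated the almost Mathieu operator. Han and Schlag [HS] treated even potentials of acceleration one, and Ge and Jitomirskaya [GJ] treated Type I operators. These results do not reach higher acceleration.
* **Perturbative results.** For $v=\lambda f$ with $|\lambda|>\lambda_0(f,\alpha)$, Eliasson [E] proved pure point spectrum. Exponential localization was obtained in 2026 by Cao, Shi and Zhang [CSZ], by Wang, You and Zhou [WYZ] for trigonometric polynomials, and by Li, Wang, You and Zhou [LWYZ]. In all these works the threshold depends on the frequency.

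### Results

We say that $H$ is **localized on** a compact interval $I$ if the following two statements hold.

**(L1)** There are sets $\Theta\subset\mathbb T$ and $\mathcal E\subset I$ of Hausdorff dimension zero with the following property. If $E\in I$ and $(\theta,E)\notin\Theta\times\mathcal E$, then every nonzero polynomially bounded solution of $H_\theta\psi=E\psi$ satisfies
$$\lim_{|n|\to\infty}\frac{\log(|\psi(n)|^2+|\psi(n-1)|^2)}{2|n|}=-L(E)<0 .$$
By Schnol's theorem, $H_\theta$ then has pure point spectrum in $I$, with exponentially decaying eigenfunctions, for every $\theta\notin\Theta$.

**(L2)** There are $C,\sigma>0$ such that the normalized eigenfunctions $\phi_s$ with eigenvalues in $I$ satisfy
$$\int_{\mathbb T}\sum_s|\phi_s(0)\phi_s(n)|\,d\theta\le Ce^{-|n|^\sigma}.$$
This gives dynamical localization in expectation.

**Theorem 1.** *Let $\alpha$ be any Diophantine number.*

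*(a) If $v$ is a trigonometric polynomial, then $H$ is localized on every compact interval on which $L>0$.*

*(b) For every nonconstant real analytic $f$ there is $\lambda_0(f)$, independent of $\alpha$, such that for $v=\lambda f$ and $|\lambda|>\lambda_0(f)$, $H$ is localized on an interval containing its whole spectrum.*

Both parts follow from one criterion. For complex $z$ and $E$ put
$$A(z,E)=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix},\qquad A_N(z,E)=A(z+(N-1)\alpha,E)\cdots A(z,E),$$
$$L(E,y)=\lim_{N\to\infty}\frac1N\int_{\mathbb T}\log\|A_N(x+iy,E)\|\,dx .$$
The limit is also an infimum, and $L(E,0)=L(E)$. The function $L(E,\cdot)$ is convex. By Avila's quantization theorem,
$$\nu_E=\frac1{2\pi}\partial_y^2L(E,y)$$
is a sum of point masses with integer weights.

**Theorem 2.** *Let $v$ be holomorphic near $S=\{z\in\mathbb C/\mathbb Z:|\operatorname{Im}z|\le h\}$. Let $L>0$ on a compact interval $I$, let $E_*\in\mathbb C\setminus\mathbb R$, and let $\Delta$ be the convex hull of $I\cup\{E_*\}$. Assume:*

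* **(H1)** *for every $E\in\Delta$, the function $L(E,\cdot)$ is affine near $h$ and near $-h$;*
* **(H2)** *$\nu_{E_*}(\{y\})\le1$ for all $|y|\le h$.*

*Then $H$ is localized on $I$.*

**Corollary 3.** *Let $v$ be any analytic potential, and let $L(E_0)>0$ at a real energy $E_0$. Either $H$ is localized on an interval around $E_0$, or $\nu_E$ has an atom of mass at least two for every nonreal $E$ near $E_0$.*

For analytic potentials not covered by Theorem 1, we do not settle the degenerate second alternative. We also do not claim $\sigma=1$ in (L2).

### The idea

Our argument has a loose parallel in the treatment of resonances by Jitomirskaya, Krüger and Liu [JKL]. For the almost Mathieu operator they assign each resonance an exponential depth and integrate over it. They also use a Wronskian argument to extract information from a deep resonance instead of discarding it. There the depth is explicit, namely $-\log|\sin\pi(2\theta+n\alpha)|$.

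For general $v$ there is no such formula. We measure depth by the deficit in the growth of the transfer matrix, and integrate it over the zeros of a finite-volume determinant. The integral is almost superharmonic in $E$, so a resonance spreads to nearby complex energies, with some loss of depth. A Wronskian inequality restores the depth at a smaller scale. Iterating, we carry the resonance to $E_*$, where it contradicts (H2).

Counting zeros of determinants comes from [GS, HS]. Our integral is a variant of the resultants used in [GS, CSZ]. Large deviations and semialgebraic counting come from [BG].

## 2. Preliminaries

We use the following known facts.

**(F1)** $L(E,y)$ is continuous in $(E,y)$, with $E$ complex [BJ, AJS].

**(F2)** For $(E,y)$ in a compact set and $\varepsilon>0$,
$$\log\|A_N(x+iy,E)\|\le N(L(E,y)+\varepsilon)+C_\varepsilon\qquad(N\ge0,\ x\in\mathbb T).$$
At a single $(E,y)$ this is Furman's theorem [F]. Uniformity follows from (F1), submultiplicativity and compactness.

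**(F3)** $L(E,\cdot)$ is piecewise affine with slopes in $2\pi\mathbb Z$. If $L(E,y_0)>0$, it is affine near $y_0$ exactly when the cocycle $A(\cdot+iy_0,E)$ is uniformly hyperbolic [A, Theorems 5 and 6]. Uniform hyperbolicity is an open condition. The stable and unstable lines are real analytic in $x$ and depend continuously on the cocycle [A, AJS].

**(F4)** If $u$ is subharmonic and bounded on a strip around $\mathbb T$, then $|\hat u(k)|\le C/|k|$ for $k\neq0$. The constant depends only on the bound and the width [B, Chapter 4].

**(F5)** A subset of $\mathbb R^3$ defined by a bounded number of polynomial equations and non-strict inequalities of degree at most $D$ has $O(D^3)$ connected components [M].

**Lemma 4.** *(a) $L(E,y)\ge L(E)$, and $L(E)>0$ for nonreal $E$.*

*(b) If $|v-E|>2$ on the circle $\operatorname{Im}z=y_0$, then $L(E,\cdot)$ is affine near $y_0$. The mass of $\nu_E$ between two such circles equals the number of zeros of $v-E$ between them.*

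*Proof.* Let $P_N(z)=\det(E-H_z|_{[0,N-1]})$. Up to sign, the entries of $A_N$ are
$$P_N(z),\quad P_{N-1}(z),\quad P_{N-1}(z+\alpha),\quad P_{N-2}(z+\alpha).$$
The ratios $r_j=P_j/P_{j-1}$ satisfy
$$r_1=E-v(z),\qquad r_{j+1}=E-v(z+j\alpha)-1/r_j .$$
The same recursion can be run from the other end of the interval.

(a) For real $E$, the convex function $L(E,\cdot)$ is even, so its minimum is at $0$. Suppose $\operatorname{Im}E>0$; the other sign is symmetric. For small $|y|$, induction gives $\operatorname{Im}r_j\ge\frac12\operatorname{Im}E$. Hence $\|A_N\|\asymp|P_N|$, and $P_N$ has a periodic holomorphic logarithm. So $L(E,\cdot)$ is constant near $0$, and convexity gives the inequality. The Thouless formula gives $L(E)>L(\operatorname{Re}E)\ge0$.

(b) Near the circle, induction gives $|r_j|>1$ and
$$\left|\frac{r_{j+1}}{E-v(z+j\alpha)}-1\right|<\frac12 .$$
Hence $\|A_N\|\asymp|P_N|$, and $P_N/\prod_{j<N}(E-v(z+j\alpha))$ has a periodic holomorphic logarithm. So $L(E,y)-\int\log|E-v(x+iy)|\,dx$ is constant near $y_0$. Now apply Jensen's formula. ∎

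We also need the following Wronskian inequality. For $B_1,B_2\in SL(2,\mathbb C)$ and $X\in\mathbb C^2$,
$$\|B_2B_1\|\,\|X\|\le\|B_1\|\,\|B_2X\|+\|B_2\|\,\|B_1^{-1}X\|.\tag{1}$$
To prove it, normalize $X$ and complete it to an orthonormal basis $X,Y$. Then $B_2B_1=B_2XX^*B_1+B_2YY^*B_1$. Also $\|Y^*B_1\|=\|B_1^{-1}X\|$, because
$$|Y^*B_1\xi|=|\det(X,B_1\xi)|=|\det(B_1^{-1}X,\xi)| .$$

## 3. Deficits

In Sections 3–6 we assume the hypotheses of Theorem 2. By Lemma 4, $L>0$ on $\Delta$.

### Charts

For $t\in\mathbb C$ put
$$q_{M,t}(z,E)=\begin{pmatrix}1&t\end{pmatrix}A_M(z,E)\begin{pmatrix}1\\t^2\end{pmatrix}.$$
This is a polynomial of degree at most three in $t$, whose coefficients are the four entries of $A_M$.

Fix $E_0\in\Delta$. By (H1), Lemma 4 and (F3), the cocycles at heights $\pm h$ are uniformly hyperbolic. Their stable and unstable lines form a compact set of area zero in $\mathbb{CP}^1$. Choose $t_0$ so that this set contains neither the span of $(1,t_0^2)^T$ nor the kernel of $(1,t_0)$.

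This transversality persists uniformly for nearby $t$, $E$ and heights. For such parameters, the direction of $A_M(z,E)(1,t^2)^T$ is uniformly close to the unstable line at $z+M\alpha$ when $M$ is large. So there are a closed disc $K_0$ centered at $E_0$, a circle $\Gamma$ centered at $t_0$, and $h'>h$ such that, for all large $M$,
$$q_{M,t}(z,E)\ne0\qquad(t\in\Gamma,\ E\in K_0,\ h\le|\operatorname{Im}z|\le h').\tag{2}$$

Shrink $K_0$ so that $L>0$ on it, and call $(K_0,\Gamma)$ a *chart*. Fix finitely many charts whose open discs cover $\Delta$, with a common $h'$. Let $K$ be the union of their closed discs, and put
$$\gamma=\min_KL>0,\qquad g=\gamma/4 .$$
From now on, constants, $o(1)$ terms and the meaning of "large" are uniform in $E\in K$, $z\in S$, the chart, and the shift $n\in\mathbb Z$ that appears below.

### Basic properties

Define the **deficit**
$$d_N(z,E)=L(E,\operatorname{Im}z)-\frac1N\log\|A_N(z,E)\| .$$
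We often omit $E$. From (F2), submultiplicativity and $\|A^{\pm1}\|\le C$ we get
$$-o(1)\le d_N\le C,\qquad|d_N(z+\alpha)-d_N(z)|\le C/N,\tag{3}$$
$$M\,d_M(z-j\alpha)\ge N\,d_N(z)-o(M)\qquad(0\le j\le M-N).\tag{4}$$

Suppose $|z-z'|+|E-E'|\le\eta\le1/N$. By (F1), (F2) and Cauchy's estimate on a bidisc of radius $2/N$,
$$\|A_N(z',E')-A_N(z,E)\|\le\eta\,e^{N(L(E,\operatorname{Im}z)+o(1))}.\tag{5}$$
In particular, for fixed $\delta>0$ and large $N$,
$$d_N(z,E)\ge\delta\ \text{ and }\ \eta\le e^{-\delta N}\quad\Longrightarrow\quad d_N(z',E')\ge\delta/2 .\tag{6}$$

The next estimate is standard. We include a proof because we need it at complex energies and heights.

**Lemma 5.** *For every $\varepsilon>0$ there is $c>0$ such that, for large $N$ and $|y|\le h$,*
$$|\{x\in\mathbb T:d_N(x+iy,E)\ge\varepsilon\}|\le e^{-cN}.$$

*Proof.* Let $u(x)=N^{-1}\log\|A_N(x+iy,E)\|$. Then $\hat u(0)\ge L(E,y)$, and $|\hat u(k)|\le C/|k|$ by (F4). Put $R=\lfloor\eta N\rfloor$ and
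$$w(x)=R^{-2}\sum_{0\le j,l<R}u(x+(j-l)\alpha).$$
By (3), we can fix $\eta$ so small that $|w-u|<\varepsilon/4$. We have $\hat w(k)=\hat u(k)F(k)$, where
$$0\le F(k)\le\min\{1,(R\|k\alpha\|_{\mathbb T})^{-2}\}.$$

Given an integer $J\ge1$, let $q$ be the largest continued fraction denominator of $\alpha$ with $q\le J$. The Diophantine condition gives $q\ge cJ^{1/\tau}$. Any $q$ consecutive multiples of $\alpha$ are $1/(2q)$-separated, so the sum of $F$ over $q$ consecutive integers is at most $C(1+q/R)$. Therefore
$$\sum_{J\le|k|<2J}|\hat w(k)|\le C(R^{-1}+J^{-1/\tau}).$$

Summing dyadically, the modes $J_0\le|k|\le e^{bN}$ contribute at most $C(b/\eta+J_0^{-1/\tau})$. Choose $J_0$ large and $b$ small so that this is less than $\varepsilon/4$. The modes $0<|k|<J_0$ contribute $o(1)$. The modes $|k|>e^{bN}$ have squared $L^2$ norm at most $Ce^{-bN}$. Chebyshev's inequality finishes the proof. ∎

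### Restoring the deficit

A deficit of any fixed size produces a deficit of a definite size at smaller scales.

**Lemma 6.** *For every $\delta>0$ there is $\kappa\in(0,1/4)$ with the following property. If $d_N(z,E)\ge\delta$, $\ell$ is large and $\ell\le\kappa N$, then $d_\ell(z+j\alpha,E)\ge\gamma/3$ for some integer $j\in[-\ell,N]$.*

*Proof.* By Lemma 5, there is $z'$ at the same height as $z$ with $|z'-z|\le e^{-cN}$ and $d_N(z')<\delta/2$. The function $\log\|A_N\|$ changes by at least $1$ between $z$ and $z'$. So some point $\zeta$ of the segment joining them satisfies
$$\|\partial_zA_N(\zeta)\|\ge e^{cN}\|A_N(\zeta)\| .$$
The product rule gives
$$\|\partial_zA_N(\zeta)\|\le C\sum_{0\le p<N}\|A_{N-p}(\zeta+p\alpha)\|\,\|A_p(\zeta)\| .$$
Hence, for some $p$, the matrices $B_1=A_p(\zeta)$ and $B_2=A_{N-p}(\zeta+p\alpha)$ satisfy
$$\|B_1\|\,\|B_2\|\ge\Lambda\|B_2B_1\|,\qquad\Lambda=e^{cN/2}.$$
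Since $\|B_2B_1\|$ is at least both $\|B_1\|/\|B_2\|$ and $\|B_2\|/\|B_1\|$, it follows that $\|B_1\|,\|B_2\|\ge\Lambda^{1/2}$.

Choose a unit vector $\xi$ with $\|B_1^{-1}\xi\|=1/\|B_1\|$. Then
$$\|B_2\xi\|\le\|B_2B_1\|/\|B_1\|\le\|B_2\|/\Lambda .$$
Let $\xi'$ be the orthogonal projection of $\xi$ onto the most contracted direction of $B_2$. Then $\|\xi-\xi'\|\le1/\Lambda$ and $\|B_2\xi'\|\le\Lambda^{-1/2}$. Define
$$X_k=\begin{cases}A_k(\zeta)B_1^{-1}\xi,&0\le k\le p,\\A_{k-p}(\zeta+p\alpha)\xi',&p<k\le N,\\0,&\text{otherwise.}\end{cases}$$

Divide this sequence by its largest norm, which is at least $\|X_p\|=1$. Say the maximum occurs at $k_0\in[0,N]$. The estimates above, together with $|\zeta-z|\le e^{-cN}$, give
$$\|X_{k+1}-A(z+k\alpha)X_k\|\le Ce^{-cN/4}\qquad(k\in\mathbb Z).$$

The exact orbit at phase $z$ through $X_{k_0}$ differs from $X_k$ by at most $C^{|k-k_0|+1}e^{-cN/4}$. If $\kappa$ is small, this orbit has norm at most $2$ for $|k-k_0|\le\kappa N$.

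Put $j=k_0-\lfloor\ell/2\rfloor$ and split $A_\ell(z+j\alpha)$ at $k_0$. By (1) and (F2),
$$\|A_\ell(z+j\alpha)\|\le e^{\ell(L(E,\operatorname{Im}z)/2+o(1))}.$$
Since $L(E,\operatorname{Im}z)\ge\gamma$, the lemma follows. ∎

Define the compact set of **resonant energies**
$$R_\delta(N,n)=\{E\in K:\ d_N(z,E)\ge\delta\text{ and }d_N(z+n\alpha,E)\ge\delta\text{ for some }z\in S\}.$$

**Corollary 7.** *For every $\delta>0$ there are $\kappa\in(0,1/4)$ and $J$ such that, for large $N$, the set $R_\delta(N,n)$ is covered by at most $J$ sets $R_g(\lfloor\kappa N\rfloor,n')$ with $|n'-n|\le2N$.*

*Proof.* Apply Lemma 6 at $z$ and at $z+n\alpha$, with $\ell=\lfloor\kappa N\rfloor$. This gives $E\in R_{\gamma/3}(\ell,n')$ with $|n'-n|\le N+\ell$. By (3), changing $n'$ by at most $\eta\ell$ keeps the deficit at least $g$, for a small constant $\eta$. We may therefore take $n'-n$ to be a multiple of $\lfloor\eta\ell\rfloor$. This leaves boundedly many choices. ∎

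## 4. The zero measure

Fix a chart $(K_0,\Gamma)$. Let $\mathbb P$ and $\mathbb E$ refer to normalized arc length for $t\in\Gamma$. We have
$$|q_{M,t}|\le C\|A_M\|,\qquad\mathbb P\big(|q_{M,t}|\le s\|A_M\|\big)\le Cs^{1/3}.\tag{7}$$
For the second bound, note that a set of probability $p$ contains four points at mutual distance at least $cp$, and use Lagrange interpolation. It follows that
$$\mathbb E\log|q_{M,t}|=\log\|A_M\|+O(1).$$

For $E\in K_0$ and large $M$, define a measure on $S$ by
$$\mu_{M,E}=\frac1M\,\mathbb E\sum_{\zeta\in S:\ q_{M,t}(\zeta,E)=0}\delta_\zeta ,$$
with zeros counted by multiplicity. Let $\nu_{M,E}$ be its image under $\zeta\mapsto\operatorname{Im}\zeta$.

By (2) and Jensen's formula, $2\pi\nu_{M,E}$ is the second derivative on $(-h',h')$ of
$$y\mapsto\frac1M\int_{\mathbb T}\mathbb E\log|q_{M,t}(x+iy,E)|\,dx .$$
By (F2), these convex functions converge to $L(E,y)$ uniformly in $(E,y)$. So the masses of $\mu_{M,E}$ are bounded by a constant $m\ge1$, and
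$$\nu_{M,E_M}\to\nu_E|_{[-h,h]}\ \text{ weakly whenever }E_M\to E.\tag{8}$$
By (2) and the argument principle, the number of zeros in $S$ does not depend on $(t,E)\in\Gamma\times K_0$. It is therefore at most $mM$.

Set
$$U_M(E)=\int L(E,\operatorname{Im}\zeta)\,d\mu_{M,E}(\zeta),\qquad U(E)=\int_{[-h,h]}L(E,y)\,d\nu_E(y).$$
By (8) and (F1), $U_M(E_M)\to U(E)$ whenever $E_M\to E$. Hence $U$ is continuous and $U_M\to U$ uniformly on $K_0$.

The next lemma shows that deficits and concentrations of zeros detect each other.

**Lemma 8.** *(a) For every $\delta>0$ there is $c\in(0,\delta)$ such that, for large $M$,*
$$d_M(z,E)\ge\delta\quad\Longrightarrow\quad\mu_{M,E}\big(D(z,e^{-cM})\big)\ge\frac{0.9}{M}.$$

*(b) For every $c>0$ and large $M$,*
$$\mu_{M,E}\big(D(z,2e^{-cM})\big)\ge M^{-2}\quad\Longrightarrow\quad d_M(z,E)\ge c/2 .$$

*Proof.* Write $L_0=L(E,\operatorname{Im}z)$.

(a) Put $\varepsilon=\delta/10$. If $c$ is small, Lemma 5 gives $z'$ at the same height as $z$ with $|z'-z|\le\frac12e^{-cM}$ and $d_M(z')<\varepsilon$. By (F1) and (F2), the function
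$$G=M(L_0+\varepsilon)-\log|q_{M,t}(\cdot,E)|$$
is nonnegative on $D(z,e^{-cM})$. By (7), $G(z)\ge11\varepsilon M-C$ for all $t$, while $G(z')\le2\varepsilon M+C$ with probability at least $0.9$.

If $q_{M,t}$ has no zero in the disc, Harnack's inequality gives $G(z)\le3G(z')$. So there is a zero in the disc with probability at least $0.9$. It lies in $S$ by (2).

(b) There is a zero in the disc with probability at least $M^{-2}/m$. For these $t$, (5) gives $|q_{M,t}(z,E)|\le e^{M(L_0-c+o(1))}$. By (7), $\|A_M(z,E)\|\le CM^6e^{M(L_0-c+o(1))}$. ∎

## 5. Resonances spread

Call a compact set **$\rho$-thick at** $E_0$ if it meets the horizontal segment $E_0+[-\rho,\rho]$ in a set of length at least $\rho^2$.

**Lemma 9.** *There are $\delta_1,\rho_0>0$ and $N_0$ with the following property. Let $N\ge N_0$, $n\in\mathbb Z$, $E_0\in\Delta$ and $0<\rho\le\rho_0$. If $R_g(N,n)$ is $\rho$-thick at $E_0$, then*
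$$\overline D(E_0,\sqrt\rho)\subset R_{\delta_1}(2N,n).$$

*Proof.* Put $M=2N$. In each chart, define the integrated depth
$$\Phi(E)=\int d_M(\zeta+n\alpha,E)\,d\mu_{M,E}(\zeta)=U_M(E)-u(E),$$
where
$$u(E)=\frac1{M^2}\,\mathbb E\sum_{\zeta\in S:\ q_{M,t}(\zeta,E)=0}\log\|A_M(\zeta+n\alpha,E)\| .$$
By (3), $\Phi\ge-o(1)$.

*Step 1: $u$ is continuous and subharmonic inside the chart.* By (2), no zero crosses $\partial S$. Hence the sum is continuous in $(t,E)$.

For fixed $t$, the numbers $e^{2\pi i\zeta}$ are the roots of a monic polynomial with coefficients holomorphic in $E$. Off a discrete set of energies, the zeros are therefore locally holomorphic functions of $E$, and each summand is subharmonic. By continuity the discrete set is removable. Averaging over $t$ proves the claim.

*Step 2: $\Phi\ge a$ on $R_g(N,n)$, for a constant $a>0$.* Let $z$ witness $E\in R_g(N,n)$, and put $z_j=z-j\alpha$ for $0\le j<N$. By (4),
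$$d_M(z_j)\ge g/3,\qquad d_M(z_j+n\alpha)\ge g/3 .$$
Take $c$ from Lemma 8(a) with $\delta=g/3$. The discs $D(z_j,e^{-cM})$ are disjoint by the Diophantine condition, so their union has mass at least $0.45$. On them, $d_M(\zeta+n\alpha)\ge c/2$ by (6). Elsewhere the integrand is at least $-o(1)$. We can therefore take $a=c/5$.

*Step 3: $\Phi\ge a/10$ on $\overline D(E_0,\sqrt\rho)$.* Put $\varepsilon=a/30$. Choose $r>0$, independent of $E_0$, so that $\overline D(E_0,r)$ lies in the interior of a chart and $|U-U(E_0)|\le\varepsilon/2$ on it. For large $N$, the superharmonic function $\Psi=U(E_0)+2\varepsilon-u$ satisfies
$$0\le\Phi+\varepsilon\le\Psi\le\Phi+3\varepsilon$$
on this disc.

Let $F=R_g(N,n)\cap(E_0+[-\rho,\rho])$, so that $\Psi\ge a$ on $F$. Let $V$ be the Green potential in $D(E_0,r)$ of normalized length on $F$. It is continuous, harmonic off $F$, and zero on the boundary circle.

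For $\rho\le r/2$ and $E'\in F$, the Green function equals $\log(1/|E-E'|)+O_r(1)$. Since $|F|\ge\rho^2$,
$$\max V\le2\log(1/\rho)+C,\qquad V\ge\tfrac12\log(1/\rho)-C\ \text{ on }\overline D(E_0,\sqrt\rho).$$
The minimum principle gives $\Psi\ge aV/\max V$. If $\rho_0$ is small, then $\Psi\ge a/5$ on $\overline D(E_0,\sqrt\rho)$, and hence $\Phi\ge a/10$ there.

*Step 4: $\Phi(E)\ge a/10$ implies $E\in R_{\delta_1}(M,n)$.* Put $\delta'=a/(20m)$ and
$$W=\{w\in S:d_M(w,E)\ge\delta'\}.$$
Since $d_M\le C$ and the total mass is at most $m$, we have $\mu_{M,E}(W-n\alpha)\ge a/(20C)$.

Take $c'$ from Lemma 8(a) with $\delta=\delta'$. By that lemma, a maximal $2e^{-c'M}$-separated subset of $W$ has at most $2mM$ points. The discs of radius $2e^{-c'M}$ about these points cover $W$. So one of the points, $w$, satisfies
$$\mu_{M,E}\big(D(w-n\alpha,2e^{-c'M})\big)\ge M^{-2}.$$
By Lemma 8(b), $d_M(w-n\alpha)\ge c'/2$. Also $d_M(w)\ge\delta'>c'/2$. Take $\delta_1=c'/2$. ∎

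**Proposition 10.** *There is $\sigma>0$ with the following property. For every $\delta>0$, all large $N$, and $5N\le|n|\le N^2$, the set $I\cap R_\delta(N,n)$ contains no interval of length $2e^{-N^\sigma}$.*

*Proof.* Let $\kappa_1,J_1$ be the constants of Corollary 7 for $\delta_1$. Decrease $\rho_0$ so that $\rho_0\le\min\{1/4,1/J_1\}$. Define $\sigma$ by $\sigma\log_2(1/\kappa_1)=1/3$.

*The basic step.* Suppose $R_g(N_1,n_1)$ is $\rho$-thick at $E_1\in\Delta$, with $N_1$ large and $\rho\le\rho_0$. By Lemma 9 and Corollary 7, $\overline D(E_1,\sqrt\rho)$ is covered by at most $J_1$ sets $R_g(N_2,n_2)$ with
$$\kappa_1N_1\le N_2\le N_1/2,\qquad|n_2-n_1|\le4N_1 .$$
Let $E_2+[-\rho',\rho']$ be any segment in this disc with $\rho'\le\rho_0$. One of the covering sets meets it in length at least $2\rho'/J_1\ge\rho'^2$, and so is $\rho'$-thick at $E_2$.

*Transport to $E_*$.* Suppose that $I\cap R_\delta(N,n)$ contains an interval with center $E_0$ and radius $\rho=e^{-N^\sigma}$. By Corollary 7, some $R_g(N_1,n_1)$ is $\rho$-thick at $E_0$, where
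$$c_\delta N\le N_1\le N/4,\qquad|n_1-n|\le2N .$$

Apply the basic step repeatedly at $E_0$, each time replacing $\rho$ by $\min\{\sqrt\rho,\rho_0\}$. After at most $\sigma\log_2N+1$ steps the radius is $\rho_0$.

Next keep the radius equal to $\rho_0$ and move the center along the segment $[E_0,E_*]\subset\Delta$ in steps of length at most $\rho_0$. This is allowed because $2\rho_0\le\sqrt{\rho_0}$. After boundedly many further steps, the covered disc contains $E_*$.

All scales used are at least $c'_\delta N^{2/3}$, so every step is valid for large $N$. The shift has changed in total by at most $2N+4N_1(1+\frac12+\cdots)\le4N$. We conclude that $E_*\in R_g(N',n')$, where
$$N^{1/2}\le N'\le N/4,\qquad N\le|n'|\le2N^2 .$$

*The contradiction at $E_*$.* Let $z$ witness this resonance, and put $M=4N'$. Consider the points
$$z-j\alpha,\qquad z+(n'-j)\alpha\qquad(0\le j<3N').$$
Since $|n'|\ge4N'$, these are $6N'$ distinct points. They all have the same height, and they are $M^{-C}$-separated by the Diophantine condition. By (4), each has deficit $d_M\ge g/5$.

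By Lemma 8(a), $\nu_{M,E_*}$ gives mass at least
$$6N'\cdot\frac{0.9}{4N'}=1.35$$
to an interval of length $2e^{-cM}$. If this happened for arbitrarily large $N$, then by (8), $\nu_{E_*}$ would have an atom of mass at least $1.35$ in $[-h,h]$. This contradicts (H2). ∎

## 6. Proof of Theorem 2

Fix $0<\delta\le\gamma/10$. Let $\mathcal B_{\delta,N}$ be the set of $(\theta,E)\in\mathbb T\times I$ for which there are integers $j,j'$ with
$$|j|,|j'|\le N^2/2,\qquad|j-j'|\ge5N,\qquad d_N(\theta+j\alpha,E)\ge\delta,\qquad d_N(\theta+j'\alpha,E)\ge\delta .$$

**Lemma 11.** *For large $N$, the set $\mathcal B_{\delta,N}$ is covered by $N^C$ rectangles with sides at most $e^{-N^{\sigma/3}}$.*

*Proof.* There are polynomially many pairs $(j,j')$. After translating $\theta$, it suffices to treat one pair $(0,n)$ with $5N\le|n|\le N^2$. After splitting $I$ into finitely many intervals, we may assume $|L(E)-L_0|\le\delta/10$ on $I$, for a constant $L_0\ge\gamma$.

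Truncate the Fourier series of $v$ at degree $CN$, with $C$ so large that the resulting transfer matrices satisfy $\|\tilde A_N-A_N\|\le1$ on $\mathbb T\times I$. Let $Z\subset\mathbb T\times I$ be defined by the Hilbert–Schmidt bounds
$$\|\tilde A_N(\theta,E)\|_{HS},\ \|\tilde A_N(\theta+n\alpha,E)\|_{HS}\le e^{N(L_0-3\delta/4)}.$$
For large $N$, the set $Z$ contains every point where both deficits are at least $\delta$. On $Z$, both deficits are at least $\delta/2$.

In the variables $(\cos2\pi\theta,\sin2\pi\theta,E)$, the set $Z$ is defined by polynomials of degree $O(N^2)$. By (F5) it has at most $N^C$ components.

Consider one component. Its energy projection is an interval in $I\cap R_{\delta/2}(N,n)$, so it has length less than $2e^{-N^\sigma}$ by Proposition 10. Fix $E'$ in this projection and put $\ell=\lfloor N^{\sigma/2}\rfloor$.

For every $(\theta,E)$ in the component, Lemma 6 and (6) give an integer $k\in[-\ell,N]$ with $d_\ell(\theta+k\alpha,E')\ge\gamma/6$. By Lemma 5, the phase projection has measure at most $2Ne^{-c\ell}\le e^{-N^{\sigma/3}}$. It is an arc, because the component is connected. ∎

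### Decay of solutions

Let $H_\theta\psi=E\psi$ with $E\in I$, and put $X_j=(\psi(j),\psi(j-1))^T$. Call $j$ **$k$-regular** if $d_{2k}(\theta+(j-k)\alpha,E)<\delta$. For such $j$ and large $k$, (1) and (F2) give
$$\|X_j\|\le e^{-k(L(E)-3\delta)}\max\{\|X_{j-k}\|,\|X_{j+k}\|\}.\tag{9}$$

Let $|n|$ be large and $k=\lceil\sqrt{2|n|}\rceil$. Suppose that $0$ is not $k$-regular and that $(\theta,E)\notin\mathcal B_{\delta,2k}$. Then every $j$ with $10k\le|j|\le2|n|$ is $k$-regular. Starting at $n$ and iterating (9) $\lfloor|n|/k\rfloor-10$ times, we obtain
$$\|X_n\|\le e^{-(L(E)-3\delta)(|n|-11k)}\max_{|j|\le2|n|}\|X_j\| .\tag{10}$$

### Proof of (L1)

Let $\Theta_{\delta,N}$ and $\mathcal E_{\delta,N}$ be the two projections of $\mathcal B_{\delta,N}$. Put
$$\Theta=\bigcup_\delta\limsup_{N\to\infty}\Theta_{\delta,N},\qquad\mathcal E=\bigcup_\delta\limsup_{N\to\infty}\mathcal E_{\delta,N},$$
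where $\delta$ runs over the rationals in $(0,\gamma/10]$. By Lemma 11, both sets have Hausdorff dimension zero.

Let $(\theta,E)\notin\Theta\times\mathcal E$, and let $\psi\ne0$ be a polynomially bounded solution. For each $\delta$, we have $(\theta,E)\notin\mathcal B_{\delta,2k}$ for all large $k$. Also $0$ is not $k$-regular for large $k$, since otherwise (9) would force $X_0=0$. Applying (10) and letting $\delta\to0$ gives
$$\limsup_{|n|\to\infty}\frac{\log\|X_n\|}{|n|}\le-L(E).$$
The matching lower bound follows from (F2), since $\|B^{-1}\|=\|B\|$ on $SL(2,\mathbb C)$.

### Proof of (L2)

We group eigenfunctions by the position of their maximum, as in [JK, JKL]. Fix $\delta=\gamma/10$ and let $|n|$ be large. For $l\in\mathbb Z$, put
$$p=\max\{|l|,|l-n|\}\ge|n|/2,\qquad k_p=\lceil\sqrt{2p}\rceil .$$

Suppose that the leftmost maximum of $|\phi_s|$ is at $l$. Then $|\phi_s(0)\phi_s(n)|\le|\phi_s(l)|^2$. Moreover $\|X_j\|\le\sqrt2\|X_l\|$ for all $j$, so by (9), $l$ is not $k_p$-regular. If $\theta+l\alpha\notin\Theta_{\delta,2k_p}$, then (10), centered at $l$, improves the bound to
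$$|\phi_s(0)\phi_s(n)|\le e^{-\gamma p/2}|\phi_s(l)|^2 .$$

By Bessel's inequality, $\sum_s|\phi_s(l)|^2\le1$. Each value of $p$ comes from at most two values of $l$. Therefore
$$\int_{\mathbb T}\sum_s|\phi_s(0)\phi_s(n)|\,d\theta\le2\sum_{p\ge|n|/2}\left(e^{-\gamma p/2}+|\Theta_{\delta,2k_p}|\right)\le Ce^{-|n|^{\sigma/7}},$$
by Lemma 11. For bounded $n$ the integral is at most $1$. This proves Theorem 2. ∎

**Proof of Corollary 3.** Choose a small $h>0$ such that $L(E_0,\cdot)$ is affine near $\pm h$. By (F1), (F3) and Lemma 4, this property and the inequality $L>0$ both persist on a disc around $E_0$. If some nonreal $E_*$ in this disc satisfies (H2), Theorem 2 applies. Otherwise the second alternative holds. ∎

## 7. Proof of Theorem 1

Suppose $v$ has minimal period $1/p$. Write $v(x)=\tilde v(px)$ and replace $(v,\alpha,\theta)$ by $(\tilde v,p\alpha,p\theta)$. The operator is unchanged, $p\alpha$ is Diophantine, and (L1) and (L2) transfer back. So we may assume that the minimal period is $1$.

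By Lemma 4(b), hypotheses (H1) and (H2) follow from two conditions that do not involve $\alpha$:

1. $|v-E|>2$ on $|\operatorname{Im}z|=h$ for all $E\in\Delta$.
2. Finitely many horizontal circles, on which $|v-E_*|>2$, cut $S$ into annuli that each contain at most one zero of $v-E_*$, counted with multiplicity.

### (a) Trigonometric polynomials

Write $v(z)=V(e^{2\pi iz})$, where $V(w)=\sum_{|k|\le d}\hat v_kw^k$ and $\hat v_d\ne0$. Near infinity, $V=\varphi^d$ for a conformal map $\varphi$ fixing infinity.

For large $E=s^d$, the function $V-E$ has $d$ large zeros
$$w_j(s)=\varphi^{-1}(\omega^js),\qquad\omega=e^{2\pi i/d},\quad0\le j<d .$$
Their moduli and mutual distances are comparable to $|s|$. The other $d$ zeros are small. They are the reflections $1/\bar w$ of the large zeros of $V-\bar E$.

Fix $j\ne l$ and put $\xi=\omega^{l-j}$. Then $w_l=\xi w_je^{\eta(s)}$, where $\eta$ is holomorphic at infinity and vanishes there.

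The Laurent polynomial $V(\xi w)-V(w)$ is nonzero, because the minimal period is $1$. It has no constant term and is real on the unit circle, so it contains a term of positive degree. Since $V(w_j)=V(w_l)$,
$$c|s|\le|V(\xi w_j)-V(w_j)|=|V(\xi w_j)-V(w_l)|\le C|s|^d|\eta(s)| .$$
Thus $\eta$ vanishes at infinity to order at most $d-1$. Along all but finitely many rays, its leading term has nonzero real part, so $|\operatorname{Re}\eta(s)|\ge c|s|^{1-d}$ for large $|s|$. Along such a ray,
$$\big||w_j|-|w_l|\big|\ge c|s|^{2-d}.$$

Choose a nonreal ray of energies along which this holds for all pairs $j\neq l$, both for $E$ and for $\bar E$. Consider a circle $|w|=\mathrm{const}$ midway between two consecutive moduli of large zeros. A point $w$ on it is at distance at least $c|s|^{2-d}$ from every large zero, and at least $c|s|$ from all but at most one of the $2d$ zeros. Therefore
$$|V(w)-E|=|\hat v_d|\,|w|^{-d}\prod_{V(w')=E}|w-w'|\ge c|s|^{-d}|s|^{2d-1}|s|^{2-d}=c|s| .$$
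This exceeds $2$ for large $|s|$.

By reflection, the small zeros are separated in the same way. The unit circle separates the small zeros from the large ones, and $|V-E|>2$ on it for large $|E|$.

Take $E_*$ far out on the chosen ray. Then take $h$ so large that condition 1 holds and $S$ contains all zeros of $v-E_*$. Both conditions hold, and Theorem 2 proves (a).

### (b) Analytic potentials

Fix $e_0\in f(\mathbb T)$. Choose $h>0$ such that $f$ is holomorphic near $S$ and $f\ne e_0$ on $\partial S$. Then choose an open disc $D_0$ centered at $e_0$, and $c>0$, such that $|f-e|\ge c$ on $\partial S$ for all $e\in D_0$.

The function $f$ has finitely many critical points in $S$. Take a small disc in $D_0\setminus\mathbb R$ that avoids their critical values. On it, the zeros of $f-e$ in $S$ are simple and are given by nonconstant holomorphic functions $z_j(e)$.

Suppose that $\operatorname{Im}(z_j-z_l)$ vanished identically for some $j\ne l$. Then $z_j-z_l$ would be a real constant $b\notin\mathbb Z$. We would have $f(z+b)=f(z)$ on an open set, and hence everywhere. This contradicts minimality of the period.

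So these harmonic functions are not identically zero, and there is a nonreal $e_*\in D_0$ at which all the zeros have distinct heights. Separate them by horizontal circles. On these circles, $|f-e_*|\ge c'>0$.

If $|\lambda|>2/\min\{c,c'\}$, then conditions 1 and 2 hold for $v=\lambda f$, $E_*=\lambda e_*$, and every compact real interval in $\lambda D_0$.

Finitely many discs $D_0$ cover $f(\mathbb T)$. For large $|\lambda|$, their dilates cover the interval $\lambda f(\mathbb T)+[-2,2]$, which contains the spectrum. By the theorem of Sorets and Spencer [SS], $L(E)>0$ for all real $E$ and all irrational $\alpha$ once $|\lambda|$ exceeds a constant depending only on $f$.

Split $\lambda f(\mathbb T)+[-2,2]$ into finitely many compact intervals, each inside one dilated disc. Theorem 2 applies to each of them, and (L1) and (L2) pass to finite unions. Every requirement on $\lambda$ depends only on $f$. ∎

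## References

[A] A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015).

[AJS] A. Avila, S. Jitomirskaya, C. Sadel, *Complex one-frequency cocycles*, J. Eur. Math. Soc. 16 (2014).

[B] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton University Press, 2005.

[BG] J. Bourgain, M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000).

[BJ] J. Bourgain, S. Jitomirskaya, *Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential*, J. Stat. Phys. 108 (2002).

[CSZ] H. Cao, Y. Shi, Z. Zhang, *Anderson localization and Hölder continuity of the integrated density of states for analytic quasiperiodic Schrödinger operators*, arXiv:2603.07180.

[E] L. H. Eliasson, *Discrete one-dimensional quasi-periodic Schrödinger operators with pure point spectrum*, Acta Math. 179 (1997).

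[F] A. Furman, *On the multiplicative ergodic theorem for uniquely ergodic systems*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).

[GJ] L. Ge, S. Jitomirskaya, *Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators*, preprint, 2024.

[GS] M. Goldstein, W. Schlag, *On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations*, Ann. of Math. 173 (2011).

[HS] R. Han, W. Schlag, *Avila's acceleration via zeros of determinants, and applications to Schrödinger cocycles*, arXiv:2212.05988.

[J1] S. Jitomirskaya, *Metal-insulator transition for the almost Mathieu operator*, Ann. of Math. 150 (1999).

[J2] S. Jitomirskaya, *One-dimensional quasiperiodic operators: global theory, duality, and sharp analysis of small denominators*, Proc. ICM 2022.

[JK] S. Jitomirskaya, H. Krüger, *Exponential dynamical localization for the almost Mathieu operator*, Comm. Math. Phys. 322 (2013).

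[JKL] S. Jitomirskaya, H. Krüger, W. Liu, *Exact dynamical decay rate for the almost Mathieu operator*, arXiv:1812.02860.

[LWYZ] X. Li, Z. Wang, J. You, Q. Zhou, *Transfer operators, canonical center dynamics, and spectral applications for long-range operators*, arXiv:2606.29154.

[M] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964).

[SS] E. Sorets, T. Spencer, *Positive Lyapunov exponents for Schrödinger operators with quasi-periodic potentials*, Comm. Math. Phys. 142 (1991).

[WYZ] Z. Wang, J. You, Q. Zhou, *Anderson localization of long-range quasi-periodic operators via dynamical rigidity*, arXiv:2603.10649.
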